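\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Fid}{\mathsf F}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\hull}{hull}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
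\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Absence of self-correction for translation-invariant stabiliser Hamiltonians in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider qudits on a three-dimensional lattice of side length $L$, subject to commuting Pauli checks of finite range which are translation-invariant in the bulk and arbitrary at the boundary. The checks may satisfy any redundancies, so the model may have phase transitions and may store classical bits for exponentially long.

For the Davies dynamics at any inverse temperature $\beta$, we show that all observables relax to one commutative algebra on the time scale
\[\tau=\exp\big(e^{C(\beta+1)}\big),\]
where $C$ does not depend on $L$. Hence the quantum memory time is at most $3\tau$ for the standard thermal encoding, and $O(L^3)$ for every encoding, whatever the decoder. This proves the long-expected statement that no translation-invariant stabiliser Hamiltonian in three dimensions is a self-correcting quantum memory in the sense of Alicki et al. It also disproves the exponential memory time conjectured by Lin, Wang and Hsieh.

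The main tool is the cycle generating function, as used by Bartholdi, Hartarsky and Mitrofanov for the triangular plaquette model. We apply it to an auxiliary system of independent lamps, which we extract from the Gibbs measure by deconvolution.
\end{abstract}

\tableofcontents

\section{Introduction}

A cold ferromagnet keeps a bit with no outside help, because reversing it requires a domain wall whose free energy grows with the sample. A system which does the same for a qubit is called a \emph{self-correcting quantum memory}. The toric code in four dimensions is one \cite{DKLP,AHHH}, while its two-dimensional version is not \cite{AFH}. The physical case of three dimensions resisted for two decades (see \cite{Brown} for a survey), until Balasubramanian, Davydova and Lin \cite{BDL} gave an example. Their Hamiltonian is built recursively and has structure on every length scale.

It is natural to ask whether a crystal can do the same. The best known candidates, such as Haah's cubic code \cite{Haah11}, are \emph{translation-invariant stabiliser Hamiltonians}, which we first describe informally (see Section~\ref{subsec:model} for definitions). Finitely many products of Pauli matrices, called checks, are repeated periodically, and all of them commute. Violated checks are called defects and cost energy. A heat bath applies single-site Pauli errors, each of which changes a few nearby checks. Information is lost when the errors build up a logical operator, that is, one which creates no defects and yet changes the state.

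Since the work of Haah \cite{Haah13}, it has been expected that no such Hamiltonian is self-correcting in three dimensions; see in particular \cite[Section~1]{BDL}. The opposite was conjectured in \cite{LWH} for suitable boundary conditions. The difficulty is that one cannot hope to prove fast convergence to equilibrium. The class contains the Ising model and the three-dimensional toric code, which mix exponentially slowly at low temperature, and it allows arbitrary local interactions between point-like and extended defects. One has to isolate a part of the system which relaxes fast whatever the rest is doing, and to show that the rest is classical.

We do so for the whole class, at all temperatures and for all boundary conditions of finite range. Informally, after a time which depends on the temperature but not on the size of the system, the only observables that remember anything commute with each other.

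\subsection{Model and notation}\label{subsec:model}

Fix integers $q\ge2$ and $m,k,r\ge1$, and set $K=\Z/q\Z$ and $\omega=e^{2\pi i/q}$. For $L>2r$, let $\T=(\Z/L\Z)^3$. Distances are in the $\ell^\infty$ metric, and $B(x,r)$ is the closed ball. Each site carries $m$ qudits of dimension $q$. An \emph{error} is an element $e$ of $\cE=(K^{2m})^\T$. It lists the exponents in a Pauli operator $W(e)=\bigotimes X^aZ^b$, where $X$ and $Z$ are the shift and clock matrices. The product $W(e)W(e')$ equals $W(e+e')$ up to a phase, and
\[W(e)W(e')=\omega^{[e,e']}W(e')W(e)\]
for a non-degenerate alternating $K$-valued form $[\cdot,\cdot]$. The support of a configuration is the set of sites where it is non-zero.

A \emph{bulk} consists of $q,m,k,r$ and of errors $\sigma_1,\dots,\sigma_k$ on $\Z^3$ supported in $B(0,r)$. To treat all boundary conditions together, we introduce the \emph{seam}
\[\Sigma=\{x\in\T\mid x_1=0\text{ or }x_2=0\text{ or }x_3=0\}.\]
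Elements of $\cS=(K^k)^\T$ are called \emph{syndromes}.

\begin{definition}[System]
A \emph{system} of size $L$ with a given bulk consists of the following.
\begin{enumerate}
\item \emph{Checks} $\sigma_{x,j}\in\cE$ for $x\in\T$ and $1\le j\le k$, such that $[\sigma_{x,j},\sigma_{x',j'}]=0$ for all indices. The check $\sigma_{x,j}$ is supported in $B(x,r)$, and it is the translate of $\sigma_j$ by $x$ whenever $x$ is at distance more than $r$ from $\Sigma$.
\item An \emph{energy} $H=\sum_{x\in\T}H_x$, where $H_x\colon\cS\to[-1,1]$ only depends on the coordinates in $B(x,r)$.
\end{enumerate}
\end{definition}

Leaving the checks unchanged at the seam gives periodic boundary conditions. Letting no interaction cross it gives a cube with arbitrary boundary checks of range $r$. The usual stabiliser Hamiltonian counts the non-zero coordinates of the syndrome, up to normalisation. We do not ask $H$ to be of this form, nor to be translation-invariant, and we make no assumption of topological order.

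Let $S_{x,j}$ be $W(\sigma_{x,j})$ times a phase such that $S_{x,j}^q=1$. For $\Phi\colon\cS\to\C$, we write $\Phi(S)$ for the operator equal to $\Phi(s)$ on the joint eigenspace where $S_{x,j}=\omega^{s_{x,j}}$ for all $x,j$. The \emph{syndrome map} $\partial\colon\cE\to\cS$ is given by $(\partial e)_{x,j}=[\sigma_{x,j},e]$, so that
\begin{equation}\label{eq:conj}
W(e)^\dagger\Phi(S)W(e)=\Phi(S+\partial e).
\end{equation}
We call $e$ \emph{logical} if $\partial e=0$. Fix a syndrome $s^*$ with non-zero eigenspace. The Pauli operators act irreducibly, so the non-zero eigenspaces are exactly those with $s\in s^*+\im\partial$, and they have a common dimension $D$. At inverse temperature $\beta>0$, the \emph{Gibbs state} and the associated scalar product and norm are
\[\rho=\frac{e^{-\beta H(S)}}{\tr e^{-\beta H(S)}},\qquad\langle O,O'\rangle=\tr(\rho\,O^\dagger O'),\qquad\|O\|^2=\langle O,O\rangle.\]

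Let $\cU$ be the set of errors with a single non-zero coordinate, equal to $\pm1$. For $a\in\cE$ and $\varepsilon\in\mathbb R$, set $V_{a,\varepsilon}=W(a)\mathbf 1\{H(S+\partial a)-H(S)=\varepsilon\}$. The \emph{Davies generator} \cite{Davies} acts on observables by
\[\cL O=i\big(H(S)O-OH(S)\big)+\sum_{a,\varepsilon}c_a(\varepsilon)\Big(V_{a,\varepsilon}^\dagger OV_{a,\varepsilon}-\tfrac12V_{a,\varepsilon}^\dagger V_{a,\varepsilon}O-\tfrac12OV_{a,\varepsilon}^\dagger V_{a,\varepsilon}\Big).\]
The rates are non-negative and satisfy the detailed balance condition $c_a(\varepsilon)=e^{-\beta\varepsilon}c_{-a}(-\varepsilon)$, which makes $\rho$ stationary. Our only other assumption is that
\begin{equation}\label{eq:rates}
c_a(\varepsilon)\ge\frac1{1+e^{\beta\varepsilon}}\qquad\text{for }a\in\cU.
\end{equation}
Thus single-qudit errors occur at least at the heat-bath rate. We write $\cN_t$ for the channel on states dual to $e^{t\cL}$. Unless stated otherwise, $C$ denotes a constant which depends only on the bulk and may change from line to line.

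\subsection{Results}

Our main result describes the observables which relax slowly.

\begin{theorem}[Slow observables commute]\label{th:main}
For any bulk there exists $C$ such that the following holds for all $\beta>0$, with
\[\tau=\exp\big(e^{C(\beta+1)}\big).\]
For every system with this bulk, of any size, there is a commutative $*$-algebra $\cM$, spanned by Pauli operators, containing the $S_{x,j}$ and preserved by $\cL$, such that
\[\big\|e^{t\cL}(O-\Pi O)\big\|\le e^{-t/\tau}\|O\|\]
for all operators $O$ and $t\ge0$. Here $\Pi$ is the Hilbert--Schmidt orthogonal projection onto $\cM$.
\end{theorem}

The algebra $\cM$ cannot be replaced by the scalars, as the magnetisation of the Ising model shows.

We turn to the storage of a qubit. An \emph{encoder} is any channel from one qubit to the system, and a \emph{decoder} is any channel in the other direction. The \emph{entanglement fidelity} $\Fid(\cN)$ of a qubit channel is the overlap of a Bell state with its image under $\cN\otimes\mathrm{id}$. It equals $1$ for the identity. The value $1/2$ is reached by measuring the qubit and keeping the outcome.

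\begin{theorem}[Loss of a qubit]\label{th:fidelity}
In the setting of Theorem~\ref{th:main}, if an encoder satisfies $\Enc(I/2)\le\kappa\rho$, then, for every decoder and $t\ge0$,
\[\Fid(\Dec\circ\cN_t\circ\Enc)\le\frac12+\sqrt\kappa\,e^{-t/\tau}.\]
\end{theorem}

Self-correction is defined in \cite{AHHH,CLBT,BDL} by means of a \emph{thermal encoding} of states $\varrho$ on $\C^D$. This is a map $\mathrm{Th}(\varrho)=\sum_s\pi(s)J_s\varrho J_s^\dagger$, where $\pi$ is the law of the syndrome in the state $\rho$ and $J_s$ is any isometry from $\C^D$ onto the eigenspace $s$.

\begin{corollary}[Memory time]\label{cor:memory}
In the setting of Theorem~\ref{th:main}, the following hold.
\begin{enumerate}
\item\label{item:thermal} Let $D\ge2$ and $t\ge3\tau$. For every thermal encoding and every channel $\mathcal R$ from the system to $\C^D$, some state $\varrho$ satisfies $\frac12\|\mathcal R\circ\cN_t\circ\mathrm{Th}(\varrho)-\varrho\|_1>1/4$.
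\item\label{item:any} Let $t\ge(m\ln q+\beta+3)L^3\tau$. Then $\Fid(\Dec\circ\cN_t\circ\Enc)<0.55$ for every encoder and decoder.
\end{enumerate}
\end{corollary}

Part~\ref{item:thermal} shows that the memory of \cite{BDL} has no translation-invariant stabiliser counterpart. Part~\ref{item:any} covers encoding in the ground space. For that encoding we exclude superpolynomial memory times, but we do not prove a bound independent of $L$.

For thermal encodings, the conclusion survives any additional dissipation which respects equilibrium.

\begin{theorem}[Other baths]\label{th:robust}
Let $\cL'$ be any Lindblad generator for which $\rho$ is stationary, and let $\cN'_t$ be dual to $e^{t(\cL+\cL')}$. Under the assumptions of Theorem~\ref{th:fidelity}, for $t>0$,
\[\Fid(\Dec\circ\cN'_t\circ\Enc)\le\frac12+\sqrt{\kappa\tau/t}.\]
\end{theorem}

\subsection{Further motivation and context}

\subsubsection{Energy barriers}

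The classical obstructions to self-correction concern the energy needed to build a logical operator. Bravyi and Terhal \cite{BT} bounded it by a constant in two dimensions. Yoshida \cite{Yoshida} did so for translation-invariant codes in three dimensions whose number of logical qubits does not depend on the size. Haah \cite{Haah13} showed that a three-dimensional translation-invariant code with topological order, if degenerate on some torus, has point-like charges which fractal operators separate at logarithmic energy cost. A logarithmic barrier does protect the cubic code up to a size depending on the temperature \cite{BH}; see also \cite{XX} on such partial self-correction.

These barrier estimates do not give a memory time bounded in $L$, and Haah's theorem does not address boundaries. Lin, Wang and Hsieh \cite[Section~3.3]{LWH} conjectured that certain translation-invariant codes on a cube, with appropriate boundary conditions, have memory time $\exp(\Theta(L))$. Corollary~\ref{cor:memory} rules this out for all boundary checks of finite range (a qudit over $\mathbb F_{p^j}$ is $j$ qudits of dimension $p$). Within stabiliser models, it also closes the route of giving up the axioms of topological order, suggested in the outlook of \cite{BDL}.

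\subsubsection{Models without local redundancies}

The general upper bounds of Temme \cite{Temme} and Baspin \cite{Baspin} control the mixing time of the whole system. Stengele, Caha, Capel and Warzel \cite{SCCW} recently proved that the cubic code mixes in logarithmic time at every temperature. The closest result to ours is due to Yin, Li, Placke and Khemani \cite{YLPK}. For qubit stabiliser Hamiltonians in any dimension in which no small non-empty set of checks multiplies to the identity, they prove a mixing time linear in the volume. Under a stronger assumption they obtain a logarithmic one for a block dynamics. This already covers the instances of \cite{LWH} without such \emph{local redundancies}.

Models with local redundancies, which include the self-correcting examples of \cite{AHHH,BDL}, fall outside their theorem, and its conclusion is false for them in general. Our results allow arbitrary redundancies. Conversely, \cite{YLPK} needs neither translation invariance nor three dimensions, and by \cite{BDL} and \cite{AHHH} we can drop neither.

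\subsubsection{From plaquette models to quantum memories}

Our starting point is the upper bound of Bartholdi, Hartarsky and Mitrofanov \cite{BHM} on the relaxation time of the triangular plaquette model. Following \cite{CFMT}, they expand the partition function of a block as a sum over \emph{cycles}. They prove that, if the block is a large dilate of the convex hull of the plaquette, the generating function of cycles is close to $1$ at any temperature. The free energy of such a block hardly depends on its boundary condition, and path coupling applies.

For a general stabiliser Hamiltonian this fails, since every local redundancy is a small cycle. We show that the idea nevertheless applies to a convolution factor of the Gibbs weight. Our count of cycles uses a thinnest cross-section, as does the minimal-cut argument of \cite{YLPK}, in place of the renormalisation of \cite{BHM}. The polynomial of Lemma~\ref{lem:P} is a version of Haah's fractal generators \cite{Haah13}. The induction in Lemma~\ref{lem:deconv} is modelled on the proof of the Lov\'asz local lemma (compare \cite{Shearer,LSS}). Finally, Section~\ref{sec:quantum} uses the cleaning lemma of \cite{BT} and the decomposition of $\cL$ into sectors from \cite{AFH,Temme}.

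\subsection{Outline of the paper}

The bath can apply a logical error $e$ by applying its restrictions to large cells, one at a time. This leaves defects on the interfaces between treated and untreated cells. If these defects cost almost no free energy, the cells behave like the spins of a high-temperature model whose global symmetry is $e$. Any observable which does not commute with $W(e)$ then decays quickly.

Section~\ref{sec:comb} is deterministic. We bound the cycle generating function (Theorem~\ref{th:cycles}) and use it to find a region $Y$ such that the logical errors supported in $Y$, and those supported in its complement, can be cut in this way (Proposition~\ref{prop:dissection}). In Section~\ref{sec:proba}, we turn the above picture into a Poincar\'e inequality (Proposition~\ref{prop:poincare}). In Section~\ref{sec:quantum}, we deduce that a slow Pauli operator can be moved both into $Y$ and out of $Y$, so that slow operators commute, and we prove the results stated above.

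\section{Combinatorial results}\label{sec:comb}

Nothing in this section depends on the energy or on the dynamics.

\subsection{Enumerative combinatorics: cycles on Newton polytopes}

Let $P=\sum_aP_ax^a$ be a non-zero Laurent polynomial in $d$ variables over $K$. Its \emph{Newton polytope} $\Delta$ is the convex hull of $\supp P\subset\Z^d$. We call $P$ \emph{monic} if $P_v$ is a unit of $K$ for every vertex $v$ of $\Delta$. For finite $\Omega\subset\Z^d$, a \emph{cycle} is a function $\phi\in K^\Omega$ such that
\begin{equation}\label{eq:cycle}
\sum_aP_a\phi(y+a)=0\qquad\text{whenever }y+\supp P\subseteq\Omega.
\end{equation}
Let $\cC_\Omega$ be the group of cycles, let $|\phi|$ be the number of non-zero coordinates of $\phi$, called its weight, and set
\[G_\Omega(t)=\sum_{\phi\in\cC_\Omega}t^{|\phi|}.\]

\begin{theorem}[Exponential estimate]\label{th:cycles}
For any monic $P$ there exists $C=C(P,q)$ such that the following holds for all $\delta\in(0,1)$ and integers $n\ge C\delta^{-2}$. If $\Omega$ is a finite union of sets of the form $(y+n\Delta)\cap\Z^d$ with $y\in\Z^d$, then
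\[\frac1{G_\Omega(1-\delta)}\ge1-|\Omega|e^{-\delta n/C}.\]
\end{theorem}

For $q=2$, $P=1+x_1+\dots+x_d$ and a single simplex, this is the generating function of \cite[Section~2.3]{BHM}.

\begin{proof}
Set $t=1-\delta$ and give each cycle the probability $\bbP(\phi)=t^{|\phi|}/G_\Omega(t)$. Since $\bbP(\phi=0)=1/G_\Omega(t)$, it suffices to show that $\bbP(\phi(x)\ne0)\le e^{-\delta n/C}$ for each $x\in\Omega$.

We first claim that, for $\Omega'\subseteq\Omega$ and $\psi\in K^{\Omega'}$,
\begin{equation}\label{eq:coset}
\bbP(\phi|_{\Omega'}=\psi)\le t^{|\psi|}.
\end{equation}
The restrictions to $\Omega\setminus\Omega'$ of the cycles extending $\psi$, if there are any, form a coset of the group obtained for $\psi=0$. The function $\chi\mapsto t^{|\chi|}=\prod_z(t+\delta\mathbf 1_{\chi(z)=0})$ has non-negative Fourier coefficients. By Poisson summation, its sum over a coset is at most its sum over the subgroup. Hence $\bbP(\phi|_{\Omega'}=\psi)\le t^{|\psi|}\bbP(\phi|_{\Omega'}=0)$, proving \eqref{eq:coset}.

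Fix $x\in\Omega$, lying in a set $y+n\Delta$ of the union. Write $(x-y)/n$ as a convex combination of at most $d+1$ vertices of $\Delta$, and let $v$ be one with coefficient at least $1/(d+1)$. With $n'=\lfloor n/(d+1)\rfloor$, we get $x+n'(\Delta-v)\subseteq y+n\Delta$. Choose an integer linear form $\lambda$ and an integer $h\ge1$, depending only on $P$ and $v$, such that $1\le\lambda(a-v)\le h$ for all $a\in\supp P\setminus\{v\}$. Let $A\ni0$ be the monoid generated by $\supp P-v$, and set
\[A_j=\{z\in A\mid\lambda(z)<jh\},\qquad J=\lfloor n'/h\rfloor,\qquad V=|A_J|.\]
An element of $A_J$ is a sum of at most $n'$ non-zero generators, so $A_J\subseteq n'(\Delta-v)$. Thus $x+A_J\subseteq\Omega$ and $V=O(n^d)$.

Let $1\le j\le J$ and $z\in A_{j-1}$. Since $P_v$ is a unit, equation \eqref{eq:cycle} at $x+z-v$ expresses $\phi(x+z)$ linearly through values $\phi(x+z')$ with $z'\in A_j$ and $\lambda(z')>\lambda(z)$. Therefore the restriction of a cycle to $x+A_j$ is a linear function of its restriction to the \emph{layer} $x+(A_j\setminus A_{j-1})$.

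Suppose that $\phi(x)\ne0$. Let $w_j$ be the weight of $\phi$ on the $j$-th layer and $W_j=w_1+\dots+w_j$. By the above, $w_j\ge1$, so $j\le W_j\le V$. For $C$ large we have $J\ge2$, and
\[\sum_{J/2<j\le J}\frac{w_j}{W_j}\le\sum_{J/2<j\le J}\ln\frac{W_j}{W_{j-1}}\le\ln V.\]
So some $j\in(J/2,J]$ satisfies $w_j\le\alpha W_j$, where $\alpha=2\ln V/J$. Given $j$ and $W_j=W$, there are at most $(qV)^{\alpha W}$ possibilities for $\phi$ on this layer, and hence on $x+A_j$. By \eqref{eq:coset},
\[\bbP(\phi(x)\ne0)\le J\sum_{W>J/2}(qV)^{\alpha W}e^{-\delta W}.\]
Finally, $J$ is of order $n$, $\alpha\ln(qV)=O(\ln^2n/n)$, $\delta\ge n^{-1/2}$ and $n\ge C$. For $C$ large we thus have $\alpha\ln(qV)\le\delta/2$, and the last display is at most $(4J/\delta)e^{-\delta J/4}\le e^{-\delta n/C}$.
\end{proof}

\subsection{Commutative algebra: isolated parts of a syndrome}

Let $R=K[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$, a Noetherian ring. Finitely supported errors and syndromes on $\Z^3$ form the modules $R^{2m}$ and $R^k$, on which the monomial $x^y$ acts as translation by $y$. The translates of $\sigma_1,\dots,\sigma_k$ define an $R$-linear syndrome map $\partial_\infty\colon R^{2m}\to R^k$. Let $\Xi$ be a finite matrix over $R$ whose rows generate the module of row vectors $v$ with $v\partial_\infty=0$. These rows are the local redundancies of the bulk. Set
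\[N=\ker\Xi\supseteq\im\partial_\infty.\]
Membership of $N$ can be tested locally, so a part of a syndrome $\partial_\infty e$ which is far from the rest belongs to $N$. For the three-dimensional toric code, $N$ is generated by single point charges and small flux loops.

\begin{lemma}[A neutralising polynomial]\label{lem:P}
There is a monic $P\in R$ with $PN\subseteq\im\partial_\infty$.
\end{lemma}

\begin{proof}
Set $Q=N/\im\partial_\infty$. Let $p$ be a prime factor of $q$ with multiplicity $v_p$. The ideal $pR$ is prime, and we denote by $R_p$ the localisation at it. In $R_p$ we have $p^{v_p}=0\ne p^{v_p-1}$, and every element is a unit times a power of $p$. Hence $\partial_\infty$ can be diagonalised over $R_p$ by row and column operations. In the new bases, its image is $\bigoplus_{i=1}^kp^{j_i}R_p$ for some $0\le j_i\le v_p$, and its left kernel is $\bigoplus_ip^{v_p-j_i}R_p$. So a vector annihilated by the left kernel is in the image. Localisation is exact, so the rows of $\Xi$ still generate the left kernel, and we get $Q\otimes R_p=0$.

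Since $Q$ is finitely generated, it is annihilated by an element of $R\setminus pR$. Every unit modulo $p$ lifts to a unit of $K$, so this element is congruent modulo $p$ to a polynomial $P^{(p)}\ne0$ whose non-zero coefficients are all units. Then $P^{(p)}Q\subseteq pQ$. Consequently $P=\prod_{p\mid q}(P^{(p)})^{v_p}$ satisfies $PQ\subseteq qQ=0$. A vertex of a Minkowski sum of polytopes decomposes uniquely, as a sum of vertices, so a product of monic polynomials is monic.
\end{proof}

We also need to write elements of $N$ in terms of generators while staying away from the corners of a face. Let $U=\{-1,0,1\}^3$ and, for finite non-empty $X\subset\Z^3$, define
\[\hull(X)=\Big\{y\in\Z^3\Bigm|u\cdot y\le\max_{z\in X}u\cdot z\text{ for all }u\in U\Big\}.\]

\begin{lemma}[Generation inside the hull]\label{lem:hull}
There are $\gamma_1,\dots,\gamma_{k_0}\in N$ such that every non-zero $s\in N$ is a $K$-linear combination of elements $x^y\gamma_j$ with $y\in\hull(\supp s)$.
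\end{lemma}

\begin{proof}
We homogenise. Grade the Noetherian ring $R'=R[z_u:u\in U]$ by $\Z^U$, giving $x^y$ the degree $(u\cdot y)_{u\in U}$ and $z_u$ the $u$-th basis vector. For $h\in\Z^U$, setting all $z_u$ to $1$ identifies the part of $(R')^k$ of degree $h$ with the elements of $R^k$ supported in
\[X_h=\{y\in\Z^3\mid u\cdot y\le h_u\text{ for all }u\in U\}.\]
The homogeneous elements which specialise into $N$ span a graded $R'$-submodule. It is generated by finitely many non-zero homogeneous elements $\gamma'_j$, with specialisations $\gamma_j\in N$. Multiplying by monomials of $R$, we may assume that $0\in\supp\gamma_j$.

Given $s$, choose $h$ with $X_h=\hull(\supp s)$. The lift of $s$ of degree $h$ is a $K$-linear combination of monomial multiples of the $\gamma'_j$, each of degree $h$. Each of these specialises to some $x^y\gamma_j$ supported in $X_h$, and then $y\in X_h$.
\end{proof}

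From now on we fix $P$ and the $\gamma_j$, as well as errors $\alpha_j\in R^{2m}$ with
\begin{equation}\label{eq:alpha}
\partial_\infty\alpha_j=P\gamma_j.
\end{equation}
We choose an integer $r_1\ge r$ such that $P$, the $\gamma_j$, the $\alpha_j$ and the entries of $\Xi$ are supported in $B(0,r_1)$, and we set $r_0=10r_1$. All of these depend only on the bulk.

\subsection{Dissection of logical errors}

The next definition describes how a logical error is cut into cells. Each interface is given a set of \emph{lamps}. A lamp $i$ has a state $\xi_i\in K$ and contributes $\xi_ig_i$ to the syndrome, for a fixed small pattern $g_i$.

\begin{definition}[Dissection]\label{def:dissection}
Let $b,\ell\ge1$ be integers and $\delta\in(0,1)$. A \emph{$(b,\ell,\delta)$-dissection} of a logical error $e$ consists of:
\begin{itemize}
\item a finite multigraph without loops, of degree at most $24$, whose vertices $c$ are called \emph{cells} and whose edges $f$, with endpoints $f^+$ and $f^-$, are called \emph{links};
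\item for each cell, an error $e_c$;
\item for each link, its own finite set $I_f$ of lamps with patterns $g_i\in\cS$, a vector $\zeta_f\in K^{I_f}$, a subgroup $M_f\subseteq K^{I_f}$ and a map $a_f\colon M_f\to\cE$.
\end{itemize}
Writing $g\xi=\sum_i\xi_ig_i$, we require the following.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} $e=\sum_ce_c$, and $\partial e_c=\sum_{f:f^+=c}g\zeta_f-\sum_{f:f^-=c}g\zeta_f$ for each cell $c$.
\item\label{D2} $\partial a_f(\xi)=g\xi$ for all $\xi\in M_f$.
\item\label{D3} Each $g_i$ is supported in a ball $B(y_i,b)$, and no site equals $y_i$ for more than $b$ lamps.
\item\label{D4} There are sets $U_c\subseteq\T$ of size at most $b\ell^3$, covering no site more than $b$ times, such that $U_c$ contains the supports of $e_c$ and of all $a_f(\xi)$ with $f$ incident to $c$.
\item\label{D5} With $M_f^\perp=\{\phi\in K^{I_f}\mid\phi\cdot\xi=0\text{ for all }\xi\in M_f\}$ and $\eta=1/200$,
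\[\sum_{\phi\in M_f^\perp}(1-\delta)^{|\phi|}\le1+\eta.\]
\end{enumerate}
\end{definition}

\begin{prop}[Two regions suffice]\label{prop:dissection}
There are $b$ and $C$, depending only on the bulk, with the following property. For every $\delta\in(0,1)$ and every system, there exist $\ell\le C\delta^{-2}$ and $Y\subseteq\T$ such that every check, every logical error supported in $Y$ and every logical error supported in $\T\setminus Y$ has a $(b,\ell,\delta)$-dissection.
\end{prop}

It will be important that $b$ does not depend on $\delta$. The rest of this subsection proves the proposition.

\subsubsection{The skeleton}

Let $\ell$ be the smallest multiple of $60$ exceeding $C_0\delta^{-2}$, where $C_0\ge1000r_0$ is large enough in terms of the bulk. A logical error whose support has at most $1000\ell^3$ sites has a dissection with one cell and no links, provided that $b\ge1000$. This takes care of the checks, and also of the case $L<10\ell$, with $Y=\T$.

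Assume that $L\ge10\ell$. Choose $\Gamma\subset\Z/L\Z$ containing $0$, such that the gaps between consecutive points have lengths in $[\ell,2\ell]$. It defines a grid of boxes with vertex set $\Gamma^3$. Write $\langle t\rangle$ for the distance from $t$ to $\Gamma$, and set
\[Y=\{x\mid\langle x_i\rangle\le r_0\text{ for at least two }i\}\cup\{x\mid\langle x_i\rangle\le\ell/4\text{ for all }i\}.\]
Thus $Y$ is made of thin tubes around the edges of the grid and large cubes around its vertices.

In both cases below, the cells are boxes with side lengths in $[\ell,4\ell]$ which partition $\T$. We let $e_c$ be the restriction of $e$ to $c$, and $U_c$ the $\ell$-neighbourhood of $c$. Then $|U_c|\le216\ell^3$, and each site is in at most $27$ of these sets. We repeatedly use that, since $\partial e=0$,
\begin{equation}\label{eq:local}
(\partial e')_x=0\quad\text{if $e'$ agrees with $e$, or with $0$, on $B(x,r)$.}
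\end{equation}

\subsubsection{Errors supported on the skeleton}

Let $e$ be logical and supported in $Y$. The cells are the products of three intervals $[t,t')$ with $t,t'$ consecutive in $\Gamma+\ell/2$, so each contains one vertex of the grid. The links are the edges of the grid. If $f$ goes from $v\in\Gamma^3$ to the next vertex in the positive $i$-th direction, then $f^+$ is the cell of $v$ and $f^-$ is the cell of the other endpoint.

The lamps of this link are the integers $t\in[\ell/3,2\ell/3]$. Let $e^t$ be the restriction of $e$ to the piece of tube
\[\{x\mid\ell/4<x_i-v_i<t\text{ and }|x_j-v_j|\le r_0\text{ for }j\ne i\},\]
and let $g_t$ be the restriction of $\partial e^t$ to the sites with $|x_i-v_i-t|\le r$. It is supported in a ball of radius $r_0+r$ centred at the point of the edge at distance $t$ from $v$. This gives \ref{D3}.

In the slab $\ell/4<x_i-v_i<3\ell/4$, the set $Y$ consists of parallel tubes at mutual distance more than $2r$. By \eqref{eq:local}, $\partial e^t$ vanishes where $\ell/4+r<x_i-v_i<t-r$. Hence $\partial e^t-g_t$ is supported near the lower end of the piece of tube and does not depend on $t$. So \ref{D2} and \ref{D4} hold with
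\[M_f=\Big\{\xi\Bigm|\sum_t\xi_t=0\Big\},\qquad a_f(\xi)=\sum_t\xi_te^t.\]
The group $M_f^\perp$ consists of the constant vectors. The sum in \ref{D5} is thus at most $1+qe^{-\delta\ell/3}\le1+\eta$.

Let $\zeta_f$ be the indicator of $t=\ell/2$. Consider a site $x$ with $|x_i-v_i-\ell/2|\le r$ and $|x_j-v_j|\le r_0+r$ for $j\ne i$. On $B(x,r)$ we have $e_{f^+}=e^{\ell/2}$ and $e_{f^-}=e-e^{\ell/2}$, while the other $e_c$ vanish. Hence $(\partial e_{f^\pm})_x=\pm(g_{\ell/2})_x$. If $x$ is not of this form for any link, then $B(x,r)$ misses $Y$ or lies in one cell, and all $(\partial e_c)_x$ vanish by \eqref{eq:local}. This proves \ref{D1}.

Translation invariance was not used here, so it does not matter that some tubes run along the seam.

\subsubsection{Errors supported off the skeleton}

Let $e$ be logical and supported in $\T\setminus Y$. The cells are now the products of three intervals $[t,t')$ with $t,t'$ consecutive in $\Gamma\setminus\{0\}$, so we never cut along the seam. The links are the two-dimensional faces of the grid which are not contained in $\Sigma$, and $f^\pm$ are the cells on the two sides of $f$. Each of the six sides of a cell consists of at most four faces, so the degree is at most $24$.

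\emph{Step 1: the defects on a face.} Let $f$ be a face in the plane $x_i=t$, where $t\in\Gamma\setminus\{0\}$, and let $j,l$ be the other two directions. Let $D_f$ be the set of sites $x$ such that $x_j$ and $x_l$ lie in the two gaps spanned by $f$, and
\begin{equation}\label{eq:Df}
|x_i-t|\le r,\qquad\langle x_j\rangle,\langle x_l\rangle\ge r_0-r,\qquad\langle x_j\rangle+\langle x_l\rangle\ge\ell/5.
\end{equation}
These sets are at distance at least $r_0-2r\ge8r_1$ from each other and at least $9r_1$ from $\Sigma$. As $L\ge10\ell$, we may identify the $\ell$-neighbourhood of $D_f$ with a subset of $\Z^3$. On a gap, $\langle\cdot\rangle$ is the minimum of two affine functions of slopes $\pm1$. So $D_f$ is defined by linear inequalities with normals in $\{-1,0,1\}^3$, and $\hull(D_f)=D_f$.

Suppose that $(\partial e_c)_x\ne0$. By \eqref{eq:local}, we have $|x_i-t|\le r$ for some $i$ and $t\in\Gamma\setminus\{0\}$, and $B(x,r)$ contains a site $y\notin Y$. Since $\langle y_i\rangle\le2r\le r_0$, both $\langle y_j\rangle$ and $\langle y_l\rangle$ exceed $r_0$, and one of them exceeds $\ell/4$. Thus $x$ belongs to some $D_f$. For $x\in D_f$, the ball $B(x,r)$ meets no cells other than $f^\pm$. Let $s_f$ be the restriction of $\partial e_{f^+}$ to $D_f$. Since $\partial e=0$, we obtain
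\begin{equation}\label{eq:faces}
\partial e_c=\sum_{f:f^+=c}s_f-\sum_{f:f^-=c}s_f.
\end{equation}

We claim that $s_f\in N$. Let $e'$ be the restriction of $e_{f^+}$ to the $3r_1$-neighbourhood of $D_f$. The $2r_1$-neighbourhood of $D_f$ meets no other $D_{f'}$ and only carries bulk checks, so $s_f=\partial e_{f^+}=\partial_\infty e'$ there. Hence $\Xi s_f=\Xi\partial_\infty e'=0$ on the $r_1$-neighbourhood of $D_f$. Outside it $\Xi s_f$ vanishes by the choice of $r_1$, proving the claim. By Lemma~\ref{lem:hull}, there are coefficients $\zeta_f(y,j)\in K$ with
\begin{equation}\label{eq:zeta}
s_f=\sum_{y\in D_f}\sum_{j=1}^{k_0}\zeta_f(y,j)\,x^y\gamma_j.
\end{equation}

\emph{Step 2: the lamps.} Let $\Delta$ be the Newton polytope of $P$ and $n=\lfloor\ell/(40r_1)\rfloor$, so that $n(\Delta-v)\subseteq[-\ell/20,\ell/20]^3$ for every vertex $v$. By \eqref{eq:Df}, a site $y\in D_f$ is at distance less than $\ell/10$ from at most one of the three planes of $\Sigma$. If there is such a plane, let $v(y)$ be a vertex of $\Delta$ which is extremal in the direction from $y$ towards that plane. Otherwise let $v(y)$ be any vertex. Then $y+n(\Delta-v(y))$ contains $y$, is no closer than $y$ to that plane, and stays at distance at least $\ell/20$ from the remaining planes. Therefore
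\[\Omega_f=\bigcup_{y\in D_f}\big(y+n(\Delta-v(y))\big)\cap\Z^3\]
contains $D_f$, lies in its $\ell/20$-neighbourhood, and is at distance at least $9r_1$ from $\Sigma$.

Set $I_f=\Omega_f\times\{1,\dots,k_0\}$ and $g_{(y,j)}=x^y\gamma_j$, and extend $\zeta_f$ by $0$. Then \ref{D1} follows from \eqref{eq:faces} and \eqref{eq:zeta}. A site belongs to at most $12$ of the sets $\Omega_f$, so \ref{D3} holds if $b\ge\max(r_1,12k_0)$.

\emph{Step 3: the cycles.} Let $M_f$ be generated by the vectors
\[\sum_aP_a\mathbf 1_{(y+a,j)},\qquad\text{where }y+\supp P\subseteq\Omega_f\text{ and }1\le j\le k_0.\]
By \eqref{eq:alpha}, the image of this vector under $g$ is $x^yP\gamma_j=\partial_\infty(x^y\alpha_j)$. The error $x^y\alpha_j$ is supported within distance $2r_1$ of $\Omega_f$, hence at distance more than $2r$ from $\Sigma$. So $\partial$ and $\partial_\infty$ agree on it. For $\xi\in M_f$, choose an expression of $\xi$ in terms of the generators, and let $a_f(\xi)$ be the same combination of the errors $x^y\alpha_j$. This gives \ref{D2} and \ref{D4}.

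Finally, \eqref{eq:cycle} says that $M_f^\perp=(\cC_{\Omega_f})^{k_0}$. For $C_0$ large, Theorem~\ref{th:cycles} applies and $\delta n\ge\sqrt n$. As $|\Omega_f|\le27\ell^3$, the sum in \ref{D5} is
\[G_{\Omega_f}(1-\delta)^{k_0}\le\big(1-27\ell^3e^{-\sqrt n/C}\big)^{-k_0}\le1+\eta,\]
again for $C_0$ large. This completes the proof of Proposition~\ref{prop:dissection}, with $b=\max(1000,r_0+r,12k_0)$.\qed

\section{Probabilistic arguments}\label{sec:proba}

In this section we work with a classical Gibbs measure on errors. For $s\in\cS$, $E\in\cE$ and $F\colon\cE\to\C$, set
\[w(s)=e^{-\beta H(s)},\qquad\mu(E)\propto w(s^*+\partial E),\qquad\cD(F)=\sum_{a\in\cU}\mu\big(|F(\cdot+a)-F|^2\big).\]
We take $b$ from Proposition~\ref{prop:dissection} and fix
\begin{equation}\label{eq:delta}
b'=b(4b+4r+1)^3,\qquad\Lambda=2^{b'}e^{2\beta b'},\qquad\delta=\frac1{2\Lambda}.
\end{equation}
Let $\nu$ be the law on $K$ of a variable which is set to $0$ with probability $1-\delta$ and is chosen uniformly otherwise.

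\subsection{Independent lamps via deconvolution}

The next lemma is the reason why we need no information on the phases of the model.

\begin{lemma}[Deconvolution]\label{lem:deconv}
Let $(g_i)_{i\in I}$ be patterns satisfying \ref{D3}, and let $(\xi_i)_{i\in I}$ be independent with law $\nu$. There is a positive function $\tilde w$ on $\cS$ such that
\[w(s)=\bbE\,\tilde w(s-g\xi)\qquad\text{for all }s\in\cS.\]
\end{lemma}

\begin{proof}
Let $T_ih(s)=q^{-1}\sum_{t\in K}h(s-tg_i)$. These operators are commuting projections. Averaging over $\xi_i$ is the operator $1-\delta+\delta T_i$, whose inverse is $(1-\delta T_i)/(1-\delta)$. For $J\subseteq I$, set
\[w_J=\prod_{i\in J}(1-\delta T_i)w.\]
Then $\tilde w=(1-\delta)^{-|I|}w_I$ satisfies the identity, and only its positivity needs proof.

We show by induction on $|J|$ that $w_J>0$ and that $T_iw_J\le\Lambda w_J$ for all $i\notin J$. By \eqref{eq:delta}, these two statements imply
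\begin{equation}\label{eq:half}
w_J/2\le w_{J\cup\{i\}}\le w_J.
\end{equation}
Assume them for all proper subsets of $J$. Then $w_J>0$, by \eqref{eq:half} or because $w_\varnothing=w$. Fix $i\notin J$, and obtain $J'$ from $J$ by removing the lamps $j$ with $y_j\in B(y_i,2b+2r)$. There are at most $b'$ of them, so \eqref{eq:half} gives $2^{-b'}w_{J'}\le w_J\le w_{J'}$.

For $t\in K$, the ratio $w(s-tg_i)/w(s)$ only involves the terms $H_x$ with $x\in B(y_i,b+r)$. It is therefore at most $e^{2\beta b'}$, and it is unchanged when multiples of the $g_j$ with $j\in J'$ are added to $s$. Multiplication by this ratio thus commutes with $T_j$ for $j\in J'$. Consequently,
\[w_J(s-tg_i)\le w_{J'}(s-tg_i)=\frac{w(s-tg_i)}{w(s)}w_{J'}(s)\le e^{2\beta b'}2^{b'}w_J(s).\]
Averaging over $t$ completes the induction.
\end{proof}

\subsection{A Poincar\'e inequality via the cycle generating function}

\begin{prop}[Poincar\'e inequality for a broken symmetry]\label{prop:poincare}
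Let $e$ be a logical error with a $(b,\ell,\delta)$-dissection. If $F\colon\cE\to\C$ satisfies $F(\cdot+e)=\lambda F$ for some $\lambda\ne1$, then
\[\mu(|F|^2)\le e^{C(\beta+1)\ell^3}\cD(F).\]
\end{prop}

\begin{proof}
We represent $\mu$ as a mixture of images of weakly interacting spin systems on the cells.

\emph{Step 1: the couplings.} Let $\nu_f=\nu^{\otimes I_f}$. Its Fourier coefficient at $\phi\in K^{I_f}$ is $(1-\delta)^{|\phi|}$. For $u\in K^{I_f}$, Poisson summation gives
\[\psi_f(u):=|M_f^\perp|\,\nu_f(u+M_f)=\sum_{\phi\in M_f^\perp}(1-\delta)^{|\phi|}\omega^{-\phi\cdot u}.\]
By \ref{D5},
\begin{equation}\label{eq:psi}
1-\eta\le\psi_f\le1+\eta.
\end{equation}

\emph{Step 2: a representation of $\mu$.} Apply Lemma~\ref{lem:deconv} to the lamps of all links together. Let $X=(E',(u_f)_f)$ be a random element of $\cE\times\prod_fK^{I_f}$ with law proportional to
\begin{equation}\label{eq:law}
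\tilde w\Big(s^*+\partial E'-\sum_fgu_f\Big)\prod_f\psi_f(u_f).
\end{equation}
Independently of $X$ and of each other, for every link $f$ and every $u\in K^{I_f}$, draw $\xi_f(u)$ from $\nu_f$ conditioned on $u+M_f$. These variables define a random map
\[\Psi(X)=E'+\sum_fa_f\big(\xi_f(u_f)-u_f\big).\]
We claim that $\Psi(X)$ has law $\mu$. By \ref{D2}, $\partial E'-\sum_fgu_f=\partial\Psi(X)-\sum_fg\xi_f(u_f)$. So the probability that $\Psi(X)=E$, that the $u_f$ take given values and that $\xi_f(u_f)=\chi_f$ for all $f$ is proportional to
\[\tilde w\Big(s^*+\partial E-\sum_fg\chi_f\Big)\prod_f\nu_f(\chi_f)\mathbf 1_{u_f\in\chi_f+M_f}.\]
Summing over the $u_f$ and then over the $\chi_f$ gives a constant times $w(s^*+\partial E)$, as claimed.

\emph{Step 3: spins on the cells.} Let a vector $\theta=(\theta_c)_c$ with entries in $K$ act by
\[\theta\cdot X=\Big(E'+\sum_c\theta_ce_c,\ \big(u_f+(\theta_{f^+}-\theta_{f^-})\zeta_f\big)_f\Big).\]
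By \ref{D1}, this group action preserves the first factor of \eqref{eq:law}. Given $X$, and independently of $\Psi$, draw $\theta$ from
\[\pi_X(\theta)\propto\prod_f\psi_f\big(u_f+(\theta_{f^+}-\theta_{f^-})\zeta_f\big).\]
Then $\theta\cdot X$ is a sample of \eqref{eq:law} conditioned on the orbit of $X$. So it has the law of $X$, and $E(\theta):=\Psi(\theta\cdot X)$ has law $\mu$.

Now condition on $X$ and $\Psi$, and set $\tilde F(\theta)=F(E(\theta))$. Adding $1$ to every $\theta_c$ preserves $\pi_X$. It leaves the second component of $\theta\cdot X$ unchanged, so it adds $e$ to $E(\theta)$ and multiplies $\tilde F$ by $\lambda$. Hence $\pi_X(\tilde F)=0$.

\emph{Step 4: path coupling.} Let $c$ and $c'$ be cells joined by $j$ links. By \eqref{eq:psi}, changing $\theta_{c'}$ multiplies each conditional probability of $\theta_c$, given the other spins, by at least $((1-\eta)/(1+\eta))^{2j}\ge1-4j\eta$. The conditional law thus moves by at most $4j\eta$ in total variation. The sum over $c$ is at most $96\eta<1/2$.

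Let $n$ be the number of cells, and consider the heat-bath chain for $\pi_X$ which updates one uniformly chosen cell. Two copies differing at one cell can be coupled so that their expected Hamming distance after a step is at most $1-1/(2n)$. Such a contraction extends to all pairs of states, and it implies a spectral gap of at least $1/(2n)$ \cite[Theorems~14.6 and~13.1]{LP}. In other words,
\begin{equation}\label{eq:gap}
\pi_X(|\tilde F|^2)\le2\sum_c\pi_X(\var_c\tilde F),
\end{equation}
where $\var_c$ is the conditional variance given all spins except $\theta_c$.

\emph{Step 5: back to single errors.} By \ref{D4}, changing $\theta_c$ changes $E(\theta)$ by an error supported in $U_c$. Hence, for every $\theta$,
\[\var_c\tilde F(\theta)\le\sum_{a:\,\supp a\subseteq U_c}|F(E(\theta)+a)-F(E(\theta))|^2.\]
Inserting this in \eqref{eq:gap} and averaging over $X$ and $\Psi$, we get
\[\mu(|F|^2)\le2\sum_c\sum_{a:\,\supp a\subseteq U_c}\mu\big(|F(\cdot+a)-F|^2\big).\]
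There are $q^{2m|U_c|}$ errors supported in $U_c$. Each is a sum of at most $2mq|U_c|$ elements of $\cU$ supported in $U_c$, and translation by a partial sum changes $\mu$ by a factor of at most $e^{C\beta|U_c|}$. By telescoping and the Cauchy--Schwarz inequality, the inner sum is at most
\[e^{C(\beta+1)|U_c|}\sum_{a\in\cU:\,\supp a\subseteq U_c}\mu\big(|F(\cdot+a)-F|^2\big).\]
Summing over $c$ and using \ref{D4} concludes the proof.
\end{proof}

\section{Application to quantum memories}\label{sec:quantum}

\subsection{The algebra of slow observables}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $\delta$ from \eqref{eq:delta}, and then $\ell\le e^{C(\beta+1)}$ and $Y$ from Proposition~\ref{prop:dissection}.

\emph{The algebra.} For a subgroup $\cA\subseteq\cE$, let $\cA^\perp$ be its annihilator for $[\cdot,\cdot]$. By duality of finite abelian groups, $\perp$ is an involution which exchanges sums and intersections. Let $\cG$ be the group generated by the checks, so that $\cG\subseteq\cG^\perp=\ker\partial$. Let $\cE_1$ and $\cE_2=\cE_1^\perp$ be the groups of errors supported in $Y$ and in $\T\setminus Y$. Set
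\[\cA=\cG+(\cG^\perp\cap\cE_1)+(\cG^\perp\cap\cE_2),\qquad\cZ=\cA^\perp=\cG^\perp\cap(\cG+\cE_2)\cap(\cG+\cE_1).\]
Then $\cG\subseteq\cZ\subseteq\cG^\perp$. For $z,z'\in\cZ$, the value of $[z,z']$ is unchanged when elements of $\cG$ are added to $z$ and $z'$. We may thus assume that $z\in\cE_1$ and $z'\in\cE_2$, and so $[z,z']=0$. Therefore the span $\cM$ of $\{W(z)\mid z\in\cZ\}$ is a commutative $*$-algebra containing the $S_{x,j}$.

\emph{Sectors.} For $z\in\cE$, let $\cV_z$ be the span of $\{W(z')\mid z'\in z+\cG\}$. Equivalently, it is the space of operators $W(z)\Phi(S)$. The space of all operators is the direct sum of these sectors over $\cE/\cG$. They are orthogonal for the Hilbert--Schmidt product, and also for $\langle\cdot,\cdot\rangle$ since $\rho\in\cV_0$. By \eqref{eq:conj}, each is preserved by conjugation with Pauli operators and by multiplication with functions of $S$ on either side. Hence each is preserved by $\cL$. The map $\Pi$ keeps the sectors with $z\in\cZ$ and removes the others.

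\emph{Dissipation.} A direct expansion gives, for any $O$,
\[\cL(O^\dagger O)-O^\dagger\cL O-(\cL O)^\dagger O=\sum_{a,\varepsilon}c_a(\varepsilon)(OV_{a,\varepsilon}-V_{a,\varepsilon}O)^\dagger(OV_{a,\varepsilon}-V_{a,\varepsilon}O).\]
Since $\rho$ is stationary, we deduce that
\begin{equation}\label{eq:dissipation}
-2\operatorname{Re}\langle O,\cL O\rangle=\sum_{a,\varepsilon}c_a(\varepsilon)\|OV_{a,\varepsilon}-V_{a,\varepsilon}O\|^2.
\end{equation}
For $a\in\cU$, the difference $H(s+\partial a)-H(s)$ is bounded by $C$ and depends on at most $C$ coordinates of $s$. So the sum $W(a)=\sum_\varepsilon V_{a,\varepsilon}$ has at most $C$ non-zero terms, and by \eqref{eq:rates} their rates are at least $e^{-C(\beta+1)}$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:lower}
-2\operatorname{Re}\langle O,\cL O\rangle\ge e^{-C(\beta+1)}\sum_{a\in\cU}\|W(a)^\dagger OW(a)-O\|^2,
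\end{equation}
where we also used that $\|\cdot\|$ is invariant under left multiplication by unitaries.

\emph{Reduction to Proposition~\ref{prop:poincare}.} Let $O=W(z)\Phi(S)$ with $z\notin\cZ$, and define
\[F(E)=\omega^{[z,E]}\Phi(s^*+\partial E).\]
If $E$ has law $\mu$, then $s^*+\partial E$ has the law of the syndrome in the state $\rho$. Moreover, $W(a)^\dagger OW(a)=\omega^{[z,a]}W(z)\Phi(S+\partial a)$ by \eqref{eq:conj}. Hence
\[\|O\|^2=\mu(|F|^2),\qquad\sum_{a\in\cU}\|W(a)^\dagger OW(a)-O\|^2=\cD(F).\]
As $z\notin\cA^\perp$, we have $[z,e]\ne0$ for some $e$ which is a check, or a logical error supported in $Y$ or in $\T\setminus Y$. Then $F(\cdot+e)=\omega^{[z,e]}F$, and $e$ has a dissection by Proposition~\ref{prop:dissection}. Proposition~\ref{prop:poincare} and \eqref{eq:lower} give
\[-\operatorname{Re}\langle O,\cL O\rangle\ge e^{-C(\beta+1)\ell^3}\|O\|^2\ge\|O\|^2/\tau,\]
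provided that the constant in $\tau$ is large enough. In the remaining sectors the left-hand side is non-negative by \eqref{eq:dissipation}. Summing over sectors, we obtain for every operator $O$
\begin{equation}\label{eq:coercive}
-\operatorname{Re}\langle O,\cL O\rangle\ge\|O-\Pi O\|^2/\tau.
\end{equation}
Since $\cL$ preserves $\ker\Pi$ and $\|O-\Pi O\|\le\|O\|$, the theorem follows from Gr\"onwall's inequality.
\end{proof}

\subsection{Consequences for the storage of a qubit}

Let $\mathsf p_1,\mathsf p_2,\mathsf p_3$ be the Pauli matrices of a qubit. The entanglement fidelity of a qubit channel is
\begin{equation}\label{eq:fid}
\Fid(\cN)=\frac14+\frac18\sum_{j=1}^3\tr\big(\mathsf p_j\cN(\mathsf p_j)\big).
\end{equation}
For a decoder, we set $O_j=\Dec^*(\mathsf p_j)$. These are Hermitian contractions, so $\|O_j\|\le1$.

\begin{lemma}[Comparison with a measurement]\label{lem:measure}
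If $\Enc(I/2)\le\kappa\rho$, then
\[\Fid(\Dec\circ\Enc)\le\frac12+\frac{\sqrt\kappa}4\sum_{j=1}^3\|O_j-\Pi O_j\|.\]
\end{lemma}

\begin{proof}
Since $\cM$ is commutative, $\Pi O=\sum_Q\tr(QO)Q/\tr Q$, where $Q$ runs over the minimal projections of $\cM$. Thus $\Pi$ is a self-dual channel which measures and then prepares a state. The channel $\Dec\circ\Pi\circ\Enc$, applied to half of a Bell pair, therefore produces a separable state, and its entanglement fidelity is at most $1/2$.

Set $B_j=O_j-\Pi O_j$, which is Hermitian. By \eqref{eq:fid}, the two fidelities differ by $\frac18\sum_j\tr(B_j\Enc(\mathsf p_j))$. Writing $\mathsf p_j$ as the difference of its spectral projections, we get
\[|\tr(B_j\Enc(\mathsf p_j))|\le2\tr\big(|B_j|\Enc(I/2)\big)\le2\sqrt{\tr\big(B_j^2\Enc(I/2)\big)}\le2\sqrt\kappa\,\|B_j\|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fidelity}]
Apply Lemma~\ref{lem:measure} to the decoder $\Dec\circ\cN_t$, whose observables are $e^{t\cL}O_j$. Since $\Pi$ commutes with $\cL$, Theorem~\ref{th:main} bounds each of the three terms by $e^{-t/\tau}$.
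\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:memory}]
\ref{item:thermal}. Let $D'=\lfloor D/2\rfloor$ and embed $\C^2\otimes\C^{D'}$ in $\C^D$. The channel $\iota(\varrho)=\varrho\otimes I/D'$ from a qubit to $\C^D$ has a left inverse $\iota'$ which is a channel. We have $\iota(I/2)\le\frac32I/D$ and $\mathrm{Th}(I/D)=\rho$, so the encoder $\mathrm{Th}\circ\iota$ has $\kappa=3/2$. By Theorem~\ref{th:fidelity}, the channel $\cN=\iota'\circ\mathcal R\circ\cN_t\circ\mathrm{Th}\circ\iota$ satisfies
\[\Fid(\cN)\le\tfrac12+\sqrt{3/2}\,e^{-3}<\tfrac58.\]
If every state were recovered with error at most $1/4$, then each of the six spectral projections $Q$ of the $\mathsf p_j$ would satisfy $\tr(Q\cN(Q))\ge3/4$. This would give $\tr(\mathsf p_j\cN(\mathsf p_j))\ge1$ for each $j$, and so $\Fid(\cN)\ge5/8$ by \eqref{eq:fid}, a contradiction.

\ref{item:any}. Since $|H|\le L^3$, we have $\rho\ge q^{-mL^3}e^{-2\beta L^3}I$. So Theorem~\ref{th:fidelity} applies to every encoder with $\kappa=q^{mL^3}e^{2\beta L^3}$, and it bounds the fidelity by $1/2+e^{-3}<0.55$.
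\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:robust}]
The computation leading to \eqref{eq:dissipation} applies to any Lindblad generator with stationary state $\rho$, so $\operatorname{Re}\langle O,\cL'O\rangle\le0$. Set $O_j(t)=e^{t(\cL+\cL')}O_j$. By \eqref{eq:coercive},
\[\frac{\mathrm d}{\mathrm dt}\sum_{j=1}^3\|O_j(t)\|^2\le-\frac2\tau\sum_{j=1}^3\|O_j(t)-\Pi O_j(t)\|^2.\]
The sum on the left starts at a value of at most $3$. Hence there is $t'\in[0,t]$ with
\[\sum_{j=1}^3\|O_j(t')-\Pi O_j(t')\|^2\le\frac{3\tau}{2t}.\]
Since $\rho$ is stationary, the encoder $\cN'_{t-t'}\circ\Enc$ satisfies the same assumption as $\Enc$. Applying Lemma~\ref{lem:measure} to it and to the decoder $\Dec\circ\cN'_{t'}$, we bound the fidelity by $\frac12+\frac34\sqrt{\kappa\tau/(2t)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFH} R.~Alicki, M.~Fannes and M.~Horodecki, \emph{On thermalization in Kitaev's 2D model}, J. Phys. A \textbf{42} (2009), 065303.

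\bibitem{AHHH} R.~Alicki, M.~Horodecki, P.~Horodecki and R.~Horodecki, \emph{On thermal stability of topological qubit in Kitaev's 4D model}, Open Syst. Inf. Dyn. \textbf{17} (2010), 1--20.

\bibitem{BDL} S.~Balasubramanian, M.~Davydova and T.-C.~Lin, \emph{A passive self-correcting quantum memory in three dimensions}, arXiv:2605.10943 (2026).

\bibitem{BHM} L.~Bartholdi, I.~Hartarsky and I.~Mitrofanov, \emph{Super-Arrhenius relaxation of the triangular plaquette model in any dimension}, arXiv:2606.16259 (2026).

\bibitem{Baspin} N.~Baspin, \emph{The free energy barrier: an Eyring--Polanyi bound for stabilizer Hamiltonians, with applications to quantum error correction}, arXiv:2509.17356 (2025).

\bibitem{BH} S.~Bravyi and J.~Haah, \emph{Analytic and numerical demonstration of quantum self-correction in the 3D Cubic Code}, arXiv:1112.3252 (2011).

\bibitem{BT} S.~Bravyi and B.~Terhal, \emph{A no-go theorem for a two-dimensional self-correcting quantum memory based on stabilizer codes}, New J. Phys. \textbf{11} (2009), 043029.

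\bibitem{Brown} B.~J.~Brown, D.~Loss, J.~K.~Pachos, C.~N.~Self and J.~R.~Wootton, \emph{Quantum memories at finite temperature}, Rev. Mod. Phys. \textbf{88} (2016), 045005.

\bibitem{CLBT} S.~Chesi, D.~Loss, S.~Bravyi and B.~M.~Terhal, \emph{Thermodynamic stability criteria for a quantum memory based on stabilizer and subsystem codes}, New J. Phys. \textbf{12} (2010), 025013.

\bibitem{CFMT} P.~Chleboun, A.~Faggionato, F.~Martinelli and C.~Toninelli, \emph{Mixing length scales of low temperature spin plaquettes models}, J. Stat. Phys. \textbf{169} (2017), 441--471.

\bibitem{Davies} E.~B.~Davies, \emph{Markovian master equations}, Comm. Math. Phys. \textbf{39} (1974), 91--110.

\bibitem{DKLP} E.~Dennis, A.~Kitaev, A.~Landahl and J.~Preskill, \emph{Topological quantum memory}, J. Math. Phys. \textbf{43} (2002), 4452--4505.

\bibitem{Haah11} J.~Haah, \emph{Local stabilizer codes in three dimensions without string logical operators}, Phys. Rev. A \textbf{83} (2011), 042330.

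\bibitem{Haah13} J.~Haah, \emph{Commuting Pauli Hamiltonians as maps between free modules}, Comm. Math. Phys. \textbf{324} (2013), 351--399.

\bibitem{LP} D.~A.~Levin and Y.~Peres, \emph{Markov chains and mixing times}, second edition, American Mathematical Society, 2017.

\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey, \emph{Domination by product measures}, Ann. Probab. \textbf{25} (1997), 71--95.

\bibitem{LWH} T.-C.~Lin, H.-P.~Wang and M.-H.~Hsieh, \emph{Proposals for 3D self-correcting quantum memory}, arXiv:2411.03115 (2024).

\bibitem{Shearer} J.~B.~Shearer, \emph{On a problem of Spencer}, Combinatorica \textbf{5} (1985), 241--245.

\bibitem{SCCW} S.~Stengele, L.~Caha, \'A.~Capel and S.~Warzel, \emph{Haah's 3D cubic code thermalizes rapidly}, arXiv:2609.39959 (2026).

\bibitem{Temme} K.~Temme, \emph{Thermalization time bounds for Pauli stabilizer Hamiltonians}, Comm. Math. Phys. \textbf{350} (2017), 603--637.

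\bibitem{XX} C.-Y.~Xu and Y.~Xu, \emph{Universally certifying partially self-correcting quantum memories in 3D translation-invariant stabilizer codes}, arXiv:2611.06469 (2026).

\bibitem{YLPK} C.~Yin, Y.~Li, B.~Placke and V.~Khemani, \emph{Local redundancies are necessary for long-lived memories in finite spatial dimensions}, arXiv:2611.29689 (2026).

\bibitem{Yoshida} B.~Yoshida, \emph{Feasibility of self-correcting quantum memory and thermal stability of topological order}, Ann. Physics \textbf{326} (2011), 2566--2633.

\end{thebibliography}
\end{document}
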